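\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,theorem,fullpage}

\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem.}[subsection]
\newtheorem{cor}[thm]{Corollary.}
\newtheorem{lem}[thm]{Lemma.}
\newtheorem{prop}[thm]{Proposition.}}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition.}
\newtheorem{subsub}[thm]{}
\newtheorem{rem}[thm]{Remark.}}
\numberwithin{equation}{section}

\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\GU}{{\rm GU}}
\newcommand{\MC}{{\rm MC}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
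\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}

\title{On Galois realizations of extensions of special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the ramification of certain Galois representations obtained by middle convolution. As a consequence, if $q$ is odd and $n$ is odd and large, then every extension of $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$ by a $p$-group, for any odd prime $p$, is a Galois group over $\QQ$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Realizing the finite simple groups is only one part of the inverse Galois problem. The passage to composite groups leads to the following question:

\medskip
\noindent{\it Let $G$ be a Galois group over $\QQ$ and let $1\to R\to E\to G\to 1$ be an extension of $G$ by a finite $p$-group $R$. Is $E$ a Galois group over $\QQ$?}
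\medskip

For $G=1$ and $p$ odd this is the theorem of Scholz and Reichardt. By the work of Shafarevich, the answer is also positive if $G$ is solvable or if the extension splits, cf.~\cite{NSW}, Chap.~IX. What remains are the non-split extensions of non-solvable groups. The essential case is that of the Frattini covers of $G$, the groups which underlie Fried's modular towers \cite{Fried}. There are infinitely many of them for each prime $p$ dividing $|G|$.

Many classical groups over $\FF_q$ of large rank are known to occur over $\QQ$, even regularly, cf.~\cite{MM}, \cite{DR00}, \cite{Nesterov}. For the special linear groups, Dettweiler and Reiter \cite{DR23} prove this for $q>3$ odd and $n>8\varphi(q-1)+11$. They also realize one chain of Frattini covers, namely the groups $\SL_n$ over the truncated Witt rings of $\FF_q$. That convolution should solve more general embedding problems for classical groups, with unipotent kernel, is suggested (over $\QQ^{\rm ab}(t)$) at the end of the introduction of \cite{De05}. We prove the following result, in which the kernel has arbitrary size and structure (cf.~Thm.~\ref{main}):

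\medskip
\noindent{\bf Theorem:} {\it Let $q$ be an odd prime power and let $k\geq 1$. There is an integer $n_0(q,k)$ with the following property. If $n\geq n_0(q,k)$ is odd, and if $R$ is a finite group whose order is odd and has at most $k$ distinct prime divisors, then every extension of $\SL_n(\FF_q)$ or $\SU_n(\FF_q)$ by $R$ is a Galois group over $\QQ$.}
\medskip

The case $k=1$ answers the above question for these groups and for all odd $p$ simultaneously. It includes all their $p$-Frattini covers, and the groups $\SL_n(\mathcal O)$ for all finite commutative local rings $\mathcal O$ with residue field $\FF_q$. We know of no earlier result of this kind for an infinite family of groups of Lie type.

By a theorem of Neukirch, it suffices to realize $\SL_n(\FF_q)$ and $\SU_n(\FF_q)$ with all ramification indices prime to $|R|$. This is the main work (Thm.~\ref{inertia}). Specializations with small inertia groups have been studied for other groups in \cite{KRS}, \cite{KNS}, \cite{KK}. In the usual constructions of classical groups, three things produce inertia of odd order: unipotent local monodromy, the Galois action on the cyclotomic branch points which are needed to obtain the field $\FF_q$, and the cyclotomic character at the prime dividing $q$.

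We obtain the field $\FF_q$ from a sheaf constructed by patching, in the manner of Harbater \cite{Harbater}. This sheaf is only defined over a number field, but the convolution of all its Galois conjugates is defined over $\QQ$. A pullback and two further convolutions lead to a family whose local monodromies are reflections. This family has a degenerate fibre which is built from the cohomology of curves $y^2=x^j-1$ with supersingular reduction. That one fibre controls the inertia at all bad primes.

The method has limits. It does not cover even $n$, even $q$ or kernels of even order, the bound $n_0$ is not made explicit, and the groups $E$ are not shown to occur regularly.

\section{Basic results and notation}

Throughout, $q$ is a power of an odd prime $\ell$. In the {\it linear case} we put $\Lambda=\FF_q$ and $G_n=\SL_n(\FF_q)$. In the {\it unitary case} we put $\Lambda=\FF_{q^2}$ and $G_n=\SU_n(\FF_q)\leq \SL_n(\Lambda)$.

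All ground fields $K$ have characteristic $0$, and $\Gamma_K$ is the absolute Galois group. The mod-$\ell$ cyclotomic character is denoted by $\omega$. A sheaf is a constructible \'etale sheaf of $\Lambda$-vector spaces. Geometric assertions are checked on complex points. For a function $h$, let $\cL(h)$ be the rank-one sheaf of the double cover $y^2=h$. The middle extension of a smooth sheaf on an open part of a curve is written $\iota_*$. If $\cB$ is a set of primes, then a {\it $\cB$-group} is a finite group whose order has all its prime divisors in $\cB$.

\subsection{Embedding problems}

\begin{thm}\label{neukirch} {\rm (Neukirch \cite{Neukirch}, cf.~\cite{NSW}, Thm.~9.5.5)}
Let $L/\QQ$ be a finite Galois extension with group $G$. Let $E$ be an extension of $G$ by a finite solvable group whose order is prime to the number of roots of unity in $L$. Assume that for every place $v$ the homomorphism $\Gamma_{\QQ_v}\to G$ lifts to $E$. Then $\Gamma_\QQ\to G$ lifts to a surjection $\Gamma_\QQ\to E$.
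\end{thm}

\begin{cor}\label{embed}
Let $L/\QQ$ be a Galois extension with finite perfect group $G$, and let $E$ be an extension of $G$ by a group $R$ of odd order. If all ramification indices of $L/\QQ$ are prime to $|R|$, then $L$ is contained in a Galois extension of $\QQ$ with group $E$.
\end{cor}

\proof The group $R$ is solvable by the Feit--Thompson theorem. The only roots of unity in $L$ are $\pm1$, since $G$ is perfect. Complex conjugation lifts to an element of order at most $2$ in $E$, since $|R|$ is odd.

Let $I\leq D\leq G$ be the inertia and decomposition group at a prime $v$. By the Schur--Zassenhaus theorem, $R$ has a complement $I'$ in the preimage of $I$, unique up to conjugation. Hence the normalizer $N$ of $I'$ in the preimage of $D$ maps onto $D$, and $N\simeq D\times_{D/I}N/I'$. The unramified homomorphism $\Gamma_{\QQ_v}\to D/I$ lifts to $N/I'$, because $\widehat\ZZ$ is free. This gives a lift $\Gamma_{\QQ_v}\to N\leq E$, and Thm.~\ref{neukirch} applies. \Endproof

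\subsection{Specialization}

\begin{subsub}\label{krasner}
Let $X$ be a variety over $\QQ$ and let $\rho$ be a homomorphism from $\pi_1(X)$ to a finite group. A point $x\in X(K)$ gives a homomorphism $\rho_x$ on $\Gamma_K$, defined up to conjugation. By Krasner's lemma, $\rho_x$ is a locally constant function of $x\in X(\QQ_v)$. The next result is a variant of a standard argument, cf.~\cite{KRS}, \cite{KNS}.
\end{subsub}

\begin{prop}\label{spec}
Let $Z\subset\AA^N_\QQ$ be a hypersurface, let $X=\AA^N\setminus Z$, and let $\rho:\pi_1(X)\to G$ be a surjection onto a finite group. Let $\cB$ be a set of primes. Assume:
\begin{enumerate}
\item[(a)] The inertia groups of $\rho$ at the generic points of $Z$ are $\cB$-groups.
\item[(b)] For every prime $v$ there is a point $x_v\in X(\QQ_v)$ such that the inertia group of $\rho_{x_v}$ is a $\cB$-group.
\end{enumerate}
Then there is a point $x\in X(\QQ)$ such that $\rho_x$ is surjective and its inertia groups at all primes are $\cB$-groups.
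\end{prop}

\proof Choose a finite set $S$ of primes such that, over $\ZZ[1/S]$, the cover given by $\rho$ is \'etale outside the closure of $Z$, and this closure is smooth outside the closure of $Z^{\rm sing}$. Let $v\notin S$, and let $x\in X(\QQ)$ be a $v$-integral point whose reduction does not lie on the closure of $Z^{\rm sing}$. By Abhyankar's lemma (\cite{SGA1}, XIII.5), the inertia group of $\rho_x$ at $v$ is contained in one of the groups in (a).

By Hilbert's irreducibility theorem, $\rho_{x_0}$ is surjective for some $x_0\in X(\QQ)$. Add to $S$ finitely many new primes $v$, unramified for $\rho_{x_0}$, whose Frobenius elements represent all conjugacy classes of $G$, and put $x_v=x_0$ for them. Since $Z^{\rm sing}$ has codimension at least $2$ in $\AA^N$, its complement satisfies strong approximation off the real place (\cite{HW}, Lem.~1.8). So there is a point $x$ which is close to $x_v$ for $v\in S$ and is as above for all $v\notin S$. By \ref{krasner}, all inertia groups of $\rho_x$ are $\cB$-groups. The image of $\rho_x$ meets every conjugacy class, so it is $G$. \Endproof

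\begin{cor}\label{points}
Let $C$ be a smooth projective connected curve over $\QQ$ with a rational point $P$, and let $C^\circ\subset C$ be open and dense. For every large prime $d$ there is a closed point of $C^\circ$ of degree $d$ such that all ramification indices of the Galois closure of its residue field divide a power of $d-1$.
\end{cor}

\proof For $d$ large, the space $H^0(C,\mathcal O(dP))$ separates $2$-jets at every point. So a general element $z$ has a pole of exact order $d$ at $P$, and $dz$ has only simple zeros. The inertia groups of the Galois closure of $z:C\to\PP^1$ at finite points then have order at most $2$. Over $\infty$, the cover is locally given by $(cz)^{1/d}$ for some $c\in\QQ^\times$. By \ref{krasner}, the fibre over $c^{-1}w^{-d}$ has splitting field $\QQ_v(\mu_d)$ if $w\in\QQ_v^\times$ is small. Now apply Prop.~\ref{spec}, including the image of $C\setminus C^\circ$ in $Z$. \Endproof

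\subsection{Degeneration}

\begin{lem}\label{degen}
Let $\cX$ be a proper semistable curve with smooth generic fibre over a henselian discrete valuation ring with residue field $K$. Let $\cD$ be a divisor in its smooth locus, finite and \'etale over the base. Let $\cG$ be a smooth sheaf on the complement of $\cD$ and of the nodes. Assume that on the special fibre, $\cG$ has local monodromy $-1$ along each branch at each node. Then $H^1(\cX_{\bar\eta},\iota_*\cG)$ is unramified, and as a $\Gamma_K$-module
$$H^1(\cX_{\bar\eta},\iota_*\cG)\simeq \bigoplus_X H^1(X,\iota_*\cG),$$
where $X$ runs through the normalized components of the geometric special fibre.
\end{lem}

\proof We compute the nearby cycles of $\iota_*\cG$. On the smooth locus of the special fibre they give the middle extension of the restriction of $\cG$, by tameness (\cite{SGA7}, XIII.2.1.11, \cite{Katz}, Lem.~4.3.8). At a node, the Milnor fibre is an annulus on which $\cG$ has monodromy $-1$, so they vanish. The claim follows from proper base change. \Endproof

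\subsection{Sheaves generated by pseudo-reflections}

A {\it pseudo-reflection} is an invertible matrix $\gamma$ such that $\gamma-1$ has rank one. It is a {\it transvection} if $\det\gamma=1$ and a {\it reflection} if $\det\gamma=-1$.

\begin{defn}
Let $\epsilon=\pm1$. Let $\cT_\epsilon(K)$ be the class of middle extension sheaves $A$ on $\AA^1_K$ with the following properties. The geometric monodromy is absolutely irreducible. The set $\Sigma_A\subset\overline K$ of singular points has $r(A)\geq2$ elements. The local monodromy is a pseudo-reflection of determinant $\epsilon$ at each point of $\Sigma_A$, and it is $-1$ at $\infty$.

To $A$ we attach two $\Gamma_K$-modules: the stalk $A_\infty$ of $\iota_*(A\otimes\cL(x))$ at $\infty$, and
$$H(A)=H^1_c(\AA^1_{\overline K},A)=H^1(\PP^1_{\overline K},\iota_*A)=H^1(\AA^1_{\overline K},A).$$
Put $a(A)=\dim A_\infty$, $b(A)=\dim H(A)$ and $\delta(A)=b(A)-a(A)$. Thus $a(A)$ is the rank of $A$. The Euler characteristic formula gives $a(A)+b(A)=r(A)$.
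\end{defn}

For odd $j\geq3$, the sheaf $Y_j=\cL(x^j-1)$ lies in $\cT_{-1}(\QQ)$, with $a=1$, $b=j-1$ and $\delta=j-2$.

\begin{subsub}
Let $\MC$ be the middle convolution with the quadratic Kummer sheaf (\cite{Katz}; see \cite{DR00}, \cite{De05} for arbitrary coefficient fields). It is geometrically an involution on irreducible sheaves with at least two finite singular points. It preserves the vanishing cycles at finite points, multiplying their monodromy by $-1$.
\end{subsub}

\begin{defn}
Let $A,A'$ be irreducible non-constant middle extension sheaves on $\CC$. We say that $A$ {\it contains} $A'$ if there are a topological disc $\Delta\subset\CC$ and an orientation preserving homeomorphism $h:\Delta\to\CC$ such that the perverse sheaf $A|_\Delta[1]$ has exactly one non-constant composition factor, namely $h^*A'[1]$.
\end{defn}

This relation is transitive. It does not change if $A$ moves in a connected family in which the singular points stay distinct. If $A$ contains $A'$, then the monodromy representation of $A'$ is the only non-trivial composition factor of $\pi_1(\Delta\setminus\Sigma_A)$ on a stalk of $A$.

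The following theorem is proved in the Appendix.

\begin{thm}\label{conv}
Let $A\in\cT_\epsilon(K)$ and $A'\in\cT_{\epsilon'}(K)$. Assume that the sums $x+y$, for $(x,y)\in\Sigma_A\times\Sigma_{A'}$, are pairwise distinct. Let $A*A'$ be the middle convolution, whose stalk at $t$ is the first cohomology of $\PP^1$ with coefficients in $A(x)\otimes A'(t-x)$, extended smoothly over $\infty$.
\begin{enumerate}
\item[(i)] $A*A'$ lies in $\cT_{\epsilon\epsilon'}(K)$, and its singular points are the sums $x+y$.
\item[(ii)] $(A*A')_\infty\simeq \big(H(A)\otimes A'_\infty\big)\oplus \big(A_\infty\otimes H(A')\big)$.
\item[(iii)] Over $K(\sqrt{-1})$ one has $H(A*A')\simeq \big(H(A)\otimes H(A')\big)\oplus \big(A_\infty\otimes A'_\infty\big)(-1)$.
\item[(iv)] If $\epsilon'=-1$, and if $A$ contains a sheaf $U\in\cT_{\pm1}(\CC)$, then $A*A'$ contains $\MC(U)$.
\end{enumerate}
In particular, $r$ and $\delta$ are multiplicative under convolution.
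\end{thm}

\section{Construction of some sheaves with small arithmetic inertia}

\subsection{Admissible integers and weights}\label{secadm}

Fix a finite set $\pi$ of odd primes which contains $\ell$ and the odd prime divisors of $|\Lambda^\times|$. Fix $e\geq2$ such that $2^e\nmid p-1$ for all $p\in\pi$.

\begin{defn}
A prime $j$ is {\it admissible} if $j\equiv1+2^e \bmod 2^{e+1}$ and $j$ is a quadratic non-residue modulo every $p\in\pi$. An integer $j>1$ is {\it admissible} if it is a product of distinct admissible primes. For such $j$, let $i(j)$ be $2^{e-1}$ times the odd part of $\varphi(j)$, and put
$$N(j)=\varphi(j)\,(\ell^{i(j)}+1).$$
\end{defn}

By Dirichlet's theorem, there are infinitely many admissible primes in every invertible residue class whose modulus is odd and prime to the elements of $\pi$.

\begin{lem}\label{adm}
If $j$ is admissible, then $\ell^{i(j)}\equiv-1\bmod j$, and no prime of $\pi$ divides $N(j)$.
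\end{lem}

\proof By quadratic reciprocity, $\ell$ is a non-residue modulo each prime factor of $j$. Its order modulo such a factor therefore has $2$-part $2^e$, which gives the congruence. Let $p\in\pi$. No prime factor of $j$ is $1$ modulo $p$, so $p\nmid\varphi(j)$. If $p$ divided $\ell^{i(j)}+1$, then $2^e$ would divide the order of $\ell$ modulo $p$, contrary to the choice of $e$. \Endproof

\begin{subsub}
Let $\cB$ be a set of primes which contains $2$ and is disjoint from $\pi$. Call a number field $K\subset\overline\QQ$ {\it $\cB$-ramified} if the inertia groups of its Galois closure over $\QQ$ are $\cB$-groups. This property is preserved by composita and by quadratic extensions.

Let $p\notin\cB$, and let $\tau$ be a pro-$p$ element of an inertia subgroup of $\Gamma_\QQ$ at some prime. Then $\tau$ lies in $\Gamma_K$ for every $\cB$-ramified $K$. Moreover, $\omega(\tau)$ has a unique square root of $p$-power order in $\FF_\ell^\times$.
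\end{subsub}

\begin{defn}
Let $K$ be $\cB$-ramified. A $\Lambda[\Gamma_K]$-module has {\it $\cB$-weight $w$} if every element $\tau$ as above acts on it as the scalar $\omega(\tau)^{-w/2}$. A sheaf $A\in\cT_\epsilon(K)$ has {\it $\cB$-weight $w$} if $A_\infty$ has $\cB$-weight $w$ and $H(A)$ has $\cB$-weight $w+1$.
\end{defn}

The $\cB$-weight is not affected by quadratic twists, and it can be checked over any $\cB$-ramified extension of $K$. It is additive in tensor products, and $\Lambda(-1)$ has $\cB$-weight $2$. So by Thm.~\ref{conv}, the convolution of sheaves of $\cB$-weights $w$ and $w'$ has $\cB$-weight $w+w'+1$. On a module of $\cB$-weight $0$, all inertia groups act through $\cB$-groups.

The next lemma is a mod-$\ell$ form of the classical criterion for supersingularity of Fermat curves, cf.~\cite{SK}.

\begin{lem}\label{super}
Let $j$ be admissible. If $\cB$ contains the prime divisors of $N(j)$, then $Y_j$ has $\cB$-weight~$0$.
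\end{lem}

\proof The module $(Y_j)_\infty$ is trivial, and $H(Y_j)$ is the first cohomology of the curve $y^2=x^j-1$. Over $\overline\FF_\ell$, the latter is a sum of lines indexed by the non-trivial characters $\chi$ of $\mu_j$. An element $\tau$ as above fixes $\QQ(\mu_j)$, because $p\nmid\varphi(j)$. So it acts on these lines by scalars $u_\chi$ of $p$-power order. We have $u_{\chi^\ell}=u_\chi^\ell$, since the module is defined over $\FF_\ell$, and $u_\chi u_{\chi^{-1}}=\omega(\tau)^{-1}$ by Poincar\'e duality. Lemma~\ref{adm} now gives
$$u_\chi^{\ell^{i(j)}+1}=\omega(\tau)^{-1}.$$
As $p\nmid\ell^{i(j)}+1$, this equation has only one solution of $p$-power order, namely $\omega(\tau)^{-1/2}$. \Endproof

\subsection{The monodromy tuples}\label{sectuples}

Let $m\geq5$ be odd and prime to $\ell$, and let $J$ be the $m\times m$-matrix with all entries $1$. In the linear case, let $u$ generate $\FF_q^\times$ and put
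$$g=J+(u-1)\,{\rm diag}(0,1,\ldots,1).$$
In the unitary case, let $u\in\Lambda^\times$ have order $q+1$ and put
$$g=1+cJ,\qquad c=(u-1)/m.$$
The latter matrix is unitary for the standard hermitian form, since it multiplies $(1,\ldots,1)$ by $u$ and fixes the orthogonal complement of this vector. In both cases $g$ is invertible and has no zero entry. Let $s_i$ be the diagonal reflection with $-1$ in position $i$.

\begin{lem}\label{tuple}
Let $U=\Lambda^m$ be a representation of a free group such that the set of images of the free generators is $\{s_i,\ gs_ig^{-1}\mid 1\leq i\leq m\}$. Let $\sigma$ be an automorphism of $\Lambda$.
\begin{enumerate}
\item[(i)] $U$ is absolutely irreducible, and $gs_1g^{-1}$ commutes with none of the $s_i$.
\item[(ii)] If $U^\sigma\simeq U$, then $\sigma=1$.
\item[(iii)] In the linear case $U^\sigma\not\simeq U^\vee$. In the unitary case $U^{(q)}\simeq U^\vee$, where $(q)$ denotes the twist by $x\mapsto x^q$.
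\end{enumerate}
\end{lem}

\proof An invariant subspace is spanned by standard basis vectors, and also by columns of $g$. The first column of $g$ is not an eigenvector of any $s_i$. Both parts of (i) thus follow from the absence of zero entries.

Let $T$ be the diagonal torus. An isomorphism $U\to U^\sigma$ is a matrix $t$ such that $t$ and $(g^\sigma)^{-1}tg$ commute with all $s_i$. Hence $g^\sigma\in TgT$, and $\sigma$ fixes all cross ratios of entries of $g$. In the linear case $g_{11}g_{22}/(g_{12}g_{21})=u$. In the unitary case $g_{11}g_{23}/(g_{13}g_{21})=(1+c)/c$. These elements generate the field $\Lambda$, which proves (ii).

In the same way, $U^\sigma\simeq U^\vee$ implies that the transpose of $g^{-1}$ lies in $Tg^\sigma T$. In the linear case this is impossible, since the $(2,3)$-entry of $g^{-1}$ is $0$. In the unitary case all generators are unitary. \Endproof

\subsection{Construction of the underlying sheaves by patching}

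Let $j_0$ be an admissible prime, let $m$ be as above, and put $r_0=j_0(m+1)-1$.

\begin{prop}\label{seed}
There are an admissible prime $d$, a number field $K$ of degree $d$ and a sheaf $U\in\cT_{-1}(K)$ with the following properties.
\begin{enumerate}
\item[(i)] $r(U)=r_0$, $a(U)=m$ and $b(U)=(m+1)(j_0-1)$.
\item[(ii)] For every embedding $K\to\CC$, the geometric monodromy of $U$ is as in Lemma~\ref{tuple}, with respect to suitable simple loops around the singular points.
\item[(iii)] If $\cB$ contains the prime divisors of $N(j_0)N(d)$, then $K$ is $\cB$-ramified and $U$ has $\cB$-weight~$0$.
\end{enumerate}
\end{prop}

\proof Let $\cX$ be the blow-up of $\PP^1_{\QQ[[s]]}$ in the ideal $(x^{j_0}-1,s^2)$. Its geometric special fibre consists of the $x$-line $X_0$ and of lines $X_\zeta$, for $\zeta\in\mu_{j_0}$. The line $X_\zeta$ has the coordinate $y=(x-\zeta)/s^2$ and meets $X_0$ at $y=\infty$. For $1\leq i\leq m$ put
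$$h_{\zeta,i}=y-i-1\quad\text{if }(\zeta,i)\neq(1,1),\qquad h_{1,1}=y^{j_0}-1.$$
Let $\cD$ be the union of the sections $x=\zeta+s^2y_0$, where $y_0$ is a root of $y\prod_i h_{\zeta,i}$.

Take the constant sheaf $\Lambda^m$ on $X_0$ and the sheaf $\bigoplus_i\cL(yh_{\zeta,i})$ on $X_\zeta$. The polynomials $yh_{\zeta,i}$ are monic of even degree, so the second sheaf is smooth at $y=\infty$, with stalk $\Lambda^m$. Map this stalk to the stalk on $X_0$ by $g$ if $\zeta=1$, and by the identity otherwise. This gluing is defined over $\QQ$ and gives a smooth sheaf on the special fibre minus $\cD$. It extends uniquely to a smooth sheaf $U'$ on $\cX\setminus\cD$. Indeed, $\cD$ has even degree on each component, and on the double cover of $\cX$ branched along $\cD$ the assertion is \cite{SGA1}, X.2.1.

Put $U=U'\otimes\cL(x^{j_0}-1)$. Its restriction to $X_0$ is $Y_{j_0}^{\oplus m}$, and its restriction to $X_\zeta$ is $\bigoplus_i\cL(j_0\zeta^{-1}h_{\zeta,i})$. The monodromy on $X_0$ is scalar. So by van Kampen's theorem, the geometric monodromy of the generic fibre is as in Lemma~\ref{tuple}. We obtain a sheaf in $\cT_{-1}(\QQ((s)))$ which satisfies (i). The sheaves $\cL(h)$ with $h$ linear have no cohomology. Hence Lemma~\ref{degen} gives
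\begin{equation}\label{seedmod}
U_\infty\simeq\Lambda^m,\qquad H(U)\simeq H(Y_{j_0})^{\oplus m}\oplus \big(H(Y_{j_0})\otimes\cL(j_0)\big),
\end{equation}
where the Galois group of $\QQ((s))$ acts on the right through $\Gamma_\QQ$.

The singular locus is defined over $\QQ(s)$, and the algebraic closure of $\QQ(s)$ in $\QQ((s))$ has the same absolute Galois group as $\QQ((s))$. Therefore $U$ and the isomorphisms \eqref{seedmod} are defined over a finite extension of $\QQ(s)$ inside $\QQ((s))$. This is the function field of a smooth projective curve $C$ with a rational point. In particular, $C$ is geometrically connected. Spreading out, we get a family of sheaves over a dense open subset $C^\circ$, all of whose members satisfy (i), (ii) and \eqref{seedmod}.

Choose a large admissible prime $d$, and specialize at a point of degree $d$ given by Cor.~\ref{points}. Then (iii) follows from \eqref{seedmod} and Lemma~\ref{super}. \Endproof

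\subsection{Descent to the rational numbers}

\begin{prop}\label{descent}
Let $d$ and $U$ be as in Prop.~\ref{seed}. For every admissible prime $j'$ there is a sheaf $F\in\cT_{1}(\QQ)$ with the following properties.
\begin{enumerate}
\item[(i)] $r(F)=r_0^dj'$, $\ \delta(F)=(r_0-2m)^d(j'-2)$ and $2^e\mid a(F)$.
\item[(ii)] $F$ contains $\MC(U)$. In the unitary case, $F^{(q)}\simeq F^\vee$ geometrically.
\item[(iii)] If $\cB$ contains the prime divisors of $N(j_0)N(d)N(j')$, then $F$ has $\cB$-weight $d$.
\end{enumerate}
\end{prop}

\proof Let $\sigma_1,\ldots,\sigma_d$ be the embeddings of $K$ into its Galois closure $\widetilde K$, and let $U_1,\ldots,U_d$ be the corresponding conjugates of $U$. The tuples $(\sigma_i(\alpha))_i$, for $\alpha\in K^\times$, are Zariski dense in $\AA^d$. So we can choose $\alpha$ such that the sums
$$\sigma_1(\alpha)x_1+\cdots+\sigma_d(\alpha)x_d+\zeta\qquad(x_i\in\Sigma_{U_i},\ \zeta\in\mu_{j'})$$
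are pairwise distinct. Replace $U$ by its direct image under $x\mapsto\alpha x$. This leaves $H(U)$ unchanged and twists $U_\infty$ by a quadratic character. Now Thm.~\ref{conv} applies successively to
$$F_0=(\cdots(U_1*U_2)*\cdots)*U_d\in\cT_{-1}(\widetilde K).$$

We claim that $F_0$ descends to $\QQ$. The Weil restriction ${\rm Res}_{K/\QQ}\AA^1$ becomes $\AA^d$ over $\widetilde K$, and the trace becomes the sum of the coordinates. The sheaf $U_1\boxtimes\cdots\boxtimes U_d$ has a descent datum, given by permuting the factors. It thus defines a sheaf $\mathcal U$ on the Weil restriction. Let $W$ be the restriction of $R^{d-1}{\rm Tr}_!\,\mathcal U$ to a dense open subset of $\AA^1_\QQ$ on which it is smooth.

Over $\widetilde K$, the complex $R{\rm Tr}_!\,\mathcal U$ is the convolution with compact supports of the $U_i$. By \eqref{shriek}, this convolution differs from the middle one by a geometrically constant sheaf at each step. Convolving a geometrically constant complex gives another such complex. Hence $W_{\widetilde K}$ has exactly one composition factor which is not geometrically constant, and this factor is $F_0$. Consider the composition factor of $W$ over $\QQ$ in which $F_0$ occurs. By Clifford's theorem, its restriction to $\widetilde K$ is a sum of conjugates of $F_0$, so it is $F_0$ itself. This proves the claim.

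Put $F=F_0*Y_{j'}$. It is a convolution of an even number $d+1$ of sheaves in $\cT_{-1}$, so it lies in $\cT_1(\QQ)$. The values of $r$ and $\delta$ follow from multiplicativity. Each factor has $b\equiv0\bmod 2^e$, so convolution with a factor of rank $a'$ takes $(a,b)$ to $(ba',aa')$ modulo $2^e$. This gives $2^e\mid a(F)$. Part (ii) follows from Thm.~\ref{conv}(iv), applied $d$ times, and from Poincar\'e duality. Part (iii) holds because all $d+1$ factors have $\cB$-weight $0$. \Endproof

\section{Galois realizations of extensions of special linear groups}

\subsection{Construction of the underlying families via middle convolution}

We keep $\pi$, $e$ and $j_0$. The sheaves constructed below have rank $D\,r(F)+(j''-2)\,a(F)$, for a variable integer $D$. We first show that finitely many choices of the other data give all large odd ranks.

\begin{lem}\label{ranks}
There are finitely many pairs $(F,j'')$, with $F$ as in Prop.~\ref{descent} and $j''$ admissible, and a finite set $\mathcal J$ of admissible primes, with the following property. Every large odd integer $n$ can be written as
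$$n=D\,r(F)+(j''-2)\,a(F),\qquad D=1+\sum_{i=1}^h(j_i-1),$$
where $(F,j'')$ is one of these pairs, $h\geq1$, and $j_1,\ldots,j_h\in\mathcal J$.
\end{lem}

\proof The greatest common divisor of the numbers $j-1$, for $j$ an admissible prime, is $2^e$. Choose a finite set $\mathcal J$ which attains it. Then every large $D\equiv1\bmod2^e$ has the required form.

Fix an odd class $\nu$ modulo $2^e$. Choose a large prime $r_0\notin\pi$ with $r_0\equiv\nu\bmod 2^e$ and $r_0\equiv-1\bmod j_0\ell$. Then $m=(r_0+1)/j_0-1$ is odd, prime to $\ell$ and at least $5$. Let $d$ be given by Prop.~\ref{seed}. Choose admissible primes $j'_\pm>r_0$ with $j'_\pm\equiv2\pm1\bmod r_0$. Let $F_\pm$ be the corresponding sheaves, with invariants $r_\pm$ and $a_\pm$. Since
$$2a_\pm=r_0^dj'_\pm-(r_0-2m)^d(j'_\pm-2),$$
the number $a_\pm$ is prime to $r_\pm$, and $a_+\equiv-a_-\bmod r_0$.

Let $n\equiv\nu\bmod2^e$. The classes $2+n/a_+$ and $2+n/a_-$ modulo $r_0$ have sum $4$, so one of them is non-zero. Choose that sign and drop it from the notation. We want an admissible $j''$ in the class $c=2+n/a$ modulo $r=r_0^dj'$. If $j'\nmid c$, we take an admissible prime in this class. If $j'\mid c$, we take $j''=j'j$, where $j\neq j'$ is an admissible prime congruent to $c/j'$ modulo $r_0^d$. We make this choice once for each class $c$.

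Now $D=(n-(j''-2)a)/r$ is an integer, and it is large if $n$ is large. We have $2^e\mid a$, and $r\equiv r_0\equiv n\bmod 2^e$ because $d\equiv j'\equiv1\bmod2^e$. Hence $D\equiv1\bmod2^e$. \Endproof

\begin{subsub}\label{family}
From now on, $\cB$ is the set of prime divisors of the numbers $N(j)$, where $j$ runs through $j_0$, the elements of $\mathcal J$, and all numbers $d$, $j'$, $j''$ occurring in Lemma~\ref{ranks}. This set is finite and does not depend on $n$. It is disjoint from $\pi$ by Lemma~\ref{adm}.

Fix a large odd $n$, written as in the lemma. Let $\AA^{D+1}_\QQ$ be the space of pairs $(f,t)$, where $f$ is a monic polynomial of degree $D$ and $t$ is a scalar. Let $Z_1$ be the hypersurface on which $f$ has a critical value in $\Sigma_F$. Let $Z_2$ be the hypersurface on which $f(t-\zeta)\in\Sigma_F$ for some $\zeta\in\mu_{j''}$. The groups
$$\cV_{(f,t)}=H^1\big(\PP^1,\iota_*(F(f(x))\otimes Y_{j''}(t-x))\big)$$
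form a smooth sheaf $\cV$ on $X=\AA^{D+1}_\QQ\setminus(Z_1\cup Z_2)$.

Suppose that $f$ has no critical value in $\Sigma_F$. Such polynomials form a connected family. If the roots of $f$ are far apart, then $f$ maps a neighbourhood of a root isomorphically onto a disc containing $\Sigma_F$. Hence $f^*F$ always has the same geometric monodromy group as $F$, and it contains $F$. Since $D$ is odd, $f^*F$ lies in $\cT_1$, with $r(f^*F)=D\,r(F)$ and $(f^*F)_\infty=F_\infty$.

For general $f$, Thm.~\ref{conv} applies to the restriction $f^*F*Y_{j''}$ of $\cV$ to the $t$-line. This restriction lies in $\cT_{-1}$ and contains $\MC(\MC(U))=U$. Its rank is
$$\big(D\,r(F)-a(F)\big)+a(F)(j''-1)=n.$$
\end{subsub}

\begin{lem}\label{reflections}
The local monodromy of $\cV$ along every geometric component of $Z_1\cup Z_2$ is a reflection.
\end{lem}

\proof For $Z_2$ this has just been shown. Let $(f,t)$ be a general point of a component of $Z_1$, and consider the transversal line $(f+\tau,t)$. At $\tau=0$, the only degeneration is one non-degenerate critical point of $f$ over a point $z\in\Sigma_F$. The vanishing cycles are concentrated at this critical point, where $Y_{j''}(t-x)$ is smooth.

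The local monodromy of $F$ at $z$ is a transvection. So near $z$, the sheaf $F$ is an extension of $\ker(\Lambda\to\Lambda_z)$ by a constant sheaf, where $\Lambda_z$ is the skyscraper sheaf. Constant sheaves have no vanishing cycles. The vanishing cycles of our family are therefore those of the double cover $x^2+\tau=0$ of the $\tau$-line, placed in degree one. They are one-dimensional, with monodromy $-1$. The claim follows from the vanishing cycle sequence. \Endproof

\begin{prop}\label{big}
The geometric monodromy group $M$ of $\cV$ has commutator subgroup $G_n$.
\end{prop}

\proof The group $M$ is absolutely irreducible by \ref{family}. It is generated by reflections, by Lemma~\ref{reflections} and because affine space is simply connected. As $n>8$, the classification of Wagner \cite{Wagner} and of Zalesskii and Serezhkin \cite{ZS} (cf.~\cite{KM}) leaves the following possibilities over $\overline\FF_\ell$:
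\begin{enumerate}
\item[(a)] $M$ is monomial, or it is $S_{n+1}$ or $S_{n+2}$, acting on the non-trivial composition factor of the permutation module.
\item[(b)] $M$ has a normal subgroup $\SL_n(\FF_{q'})$, $\SU_n(\FF_{q'})$ or $\Omega_n(\FF_{q'})$ in its natural representation, where $q'$ is a power of $\ell$.
\end{enumerate}

In case (a), each reflection involves at most two indices. In a set of commuting reflections, at most two members involve any given index. So any reflection commutes with all but at most four members of such a set. On the other hand, $\cV$ contains $U$ on a general $t$-line. Let $\gamma_i=1+v_i\otimes\xi_i$ ($1\leq i\leq5$) and $\gamma$ be local monodromies which induce $s_i$ and $gs_1g^{-1}$ on the subquotient $U$. The scalars $\xi_i(v_{i'})$ can be computed in this subquotient, so they vanish for $i\neq i'$. Thus the $\gamma_i$ commute with each other. By Lemma~\ref{tuple}(i), $\gamma$ commutes with none of them. This excludes (a).

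In the three cases of (b), the normal subgroup preserves an isomorphism
$$\cV^{(q')}\simeq\cV,\qquad \cV^{(q')}\simeq\cV^\vee,\qquad \cV\simeq\cV^\vee,$$
respectively. This isomorphism is $M$-equivariant up to a character. The character is trivial, since a non-trivial scalar multiple of a reflection is not a reflection. Passing to the unique non-trivial composition factor on a disc, we get the same isomorphism for $U$.

In the linear case, Lemma~\ref{tuple} leaves only $\SL_n(\FF_{q'})$ with $\FF_q\subset\FF_{q'}$. As $M\leq\GL_n(\FF_q)$, this subgroup is $G_n$.

In the unitary case, Poincar\'e duality gives $\cV^{(q)}\simeq\cV^\vee$, so $M\leq\GU_n(\FF_q)$. The orthogonal group would give $U^{(q)}\simeq U$, contrary to Lemma~\ref{tuple}(ii). The group $\SL_n(\FF_{q'})$ would have $\FF_{q^2}\subset\FF_{q'}$, and would be larger than $\GU_n(\FF_q)$. For $\SU_n(\FF_{q'})$ we get $x^{q'}=x^q$ on $\Lambda$, hence $q'\geq q$, and the subgroup is $G_n$.

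In both cases $M/G_n$ is abelian and $G_n$ is perfect. \Endproof

The prime $d$ belonging to $F$ is odd, so we can form the Tate twist $\cV'=\cV(\frac{d+1}{2})$.

\begin{prop}\label{local}
For every prime $v$ there is a point of $X(\QQ)$ at which the inertia group of $v$ acts on $\cV'$ through a $\cB$-group.
\end{prop}

\proof Consider the monic polynomial of degree $D$ given by
$$f_s(x)=x\prod_{i=1}^h\ \prod_{1\neq\zeta\in\mu_{j_i}}\big(x-s^{-2i}(\zeta-1)\big)\ \in\ \QQ[s^{-1}][x].$$
Take the semistable model of $\PP^1$ at $s=0$ whose geometric special fibre has the following components. There is a chain of lines $X_1,\ldots,X_h$ with coordinates $w_i=1+s^{2i}x$. For each root $z$ of $f_s$ there is a further line $X_z$ with coordinate $y=f_s'(z)(x-z)$. The nodes of $X_i$ at finite distance are the points $w_i\in\mu_{j_i}$.

On $X_z$ the function $f_s$ reduces to $y$, so $f_s^*F$ restricts to $F$. This accounts for all finite singular points of $f_s^*F$. Along $X_i$ the function $f_s$ has a pole of even order. Its leading coefficient is a constant $c_i$ times $w_i^{j_i}-1$ times a square, because the number of roots which reduce to $w_i=1$ is odd. So $f_s^*F$ is unramified along $X_i$, and it restricts to $F_\infty\otimes\cL(c_i)\otimes Y_{j_i}$.

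All nodes have local monodromy $-1$. By Lemma~\ref{degen}, the sheaf $s\mapsto H(f_s^*F)$ extends smoothly over $s=0$. Over the $\cB$-ramified field generated by the $\mu_{j_i}$ and the $\sqrt{c_i}$, its stalk at $0$ is
$$H(F)^{\oplus D}\oplus\bigoplus_{i=1}^h F_\infty\otimes H(Y_{j_i}).$$
By Prop.~\ref{descent}(iii) and Lemma~\ref{super}, this stalk has $\cB$-weight $d+1$.

Choose $s\in\QQ^\times$ which is $v$-adically small, and then a general $f\in\QQ[x]$ which is $v$-adically close to $f_s$. By \ref{krasner}, $H(f^*F)$ is isomorphic to the above stalk as a $\Gamma_{\QQ_v}$-module. Finally, choose $t\in\QQ$ which is $v$-adically large. By Thm.~\ref{conv}(ii) and \ref{krasner}, the $\Gamma_{\QQ_v}$-module $\cV_{(f,t)}$ is a quadratic twist of
$$H(f^*F)\oplus \big(F_\infty\otimes H(Y_{j''})\big).$$
The second summand also has $\cB$-weight $d+1$. So for $p\notin\cB$, all pro-$p$ elements of the inertia group act trivially on $\cV'_{(f,t)}$. \Endproof

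\subsection{Galois realizations with small inertia groups, and their extensions}

\begin{thm}\label{inertia}
Let $q$ be an odd prime power and let $\pi$ be a finite set of odd primes. There is a finite set $\cB$ of primes, disjoint from $\pi$, such that the following holds for all large odd $n$. The group $G_n$ is the Galois group of an extension of $\QQ$ all of whose inertia groups are $\cB$-groups.
\end{thm}

\proof We may enlarge $\pi$ as in Section~\ref{secadm}. Let $\cB$ and $X$ be as in \ref{family}, and let $\rho'$ be the monodromy representation of $\cV'$. By Prop.~\ref{big}, it takes values in the normalizer $N$ of $G_n$ in $\GL_n(\Lambda)$. This normalizer is $\GL_n(\FF_q)$, resp.~$\Lambda^\times\cdot\GU_n(\FF_q)$. In both cases $N/G_n$ is abelian of order $|\Lambda^\times|$.

The map $\Lambda^\times\to N/G_n$ has a kernel of odd order, since $n$ is odd. So it is an isomorphism on Sylow $2$-subgroups. Hence there is a character $\chi:\pi_1(X)\to\Lambda^\times$ of $2$-power order such that $\rho=\rho'\otimes\chi$ induces a homomorphism
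$$\bar\rho:\pi_1(X)\to N/G_n$$
of odd order. By Lemma~\ref{reflections} and Prop.~\ref{local}, $\rho$ satisfies conditions (a) and (b) of Prop.~\ref{spec}.

The order of $\bar\rho$ has all its prime divisors in $\pi$, and $\pi$ is disjoint from $\cB$. So by (a), $\bar\rho$ is unramified on affine space, and hence comes from $\Gamma_\QQ$. By (b), it is then unramified at all primes, and hence trivial. Thus $\rho$ has image in $G_n$. Its geometric image has commutator subgroup $G_n$, so $\rho$ is surjective. The theorem now follows from Prop.~\ref{spec}. \Endproof

\begin{thm}\label{main}
Let $q$ be an odd prime power and let $k\geq1$. There is an integer $n_0(q,k)$ such that the following holds for all odd $n\geq n_0(q,k)$. Let
$$1\to R\to E\to G\to1$$
be an exact sequence of finite groups, where $G$ is $\SL_n(\FF_q)$, $\SU_n(\FF_q)$ or a quotient of one of these groups. If $|R|$ is odd and has at most $k$ distinct prime divisors, then $E$ is a Galois group over $\QQ$.
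\end{thm}

\proof Replacing $E$ by $E\times_GG_n$, of which it is a quotient, we may assume that $G=G_n$. Apply Thm.~\ref{inertia} $k+1$ times, taking for $\pi$ each time the odd primes in the sets $\cB$ obtained before. This gives finite sets $\cB_0,\ldots,\cB_k$, no two of which have an odd prime in common. Let $n_0(q,k)$ be a bound for $n$ which is valid for all of them, in both the linear and the unitary case.

One of the sets $\cB_i$ contains no prime divisor of $|R|$. The corresponding $G_n$-extension of $\QQ$ satisfies the assumptions of Cor.~\ref{embed}. \Endproof

\begin{cor}
Let $q$ be odd and let $n\geq n_0(q,1)$ be odd. Then the following groups are Galois groups over $\QQ$:
\begin{enumerate}
\item[(i)] every finite quotient of the universal $p$-Frattini cover of ${\rm PSL}_n(\FF_q)$ or ${\rm PSU}_n(\FF_q)$, for every odd prime $p$;
\item[(ii)] the group $\SL_n(\mathcal O)$, for every finite commutative local ring $\mathcal O$ with residue field $\FF_q$.
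\end{enumerate}
\end{cor}

\proof Each of these groups is an extension of a quotient of $G_n$ by a $p$-group, with $p=\ell$ in (ii). \Endproof

\begin{rem}
The condition on inertia is close to being necessary. Suppose that a $G$-extension of $\QQ$ admits solutions to all embedding problems with $p$-group kernel, and let $v\neq p$ be a prime. By compactness, $\Gamma_{\QQ_v}\to G$ lifts to the universal $p$-Frattini cover, whose Sylow $p$-subgroups are free pro-$p$. A Sylow $p$-subgroup of $\Gamma_{\QQ_v}$ is a non-abelian group $\ZZ_p\rtimes\ZZ_p$. Every homomorphism from it to a free pro-$p$ group kills its inertia part. So the ramification index at $v$ is prime to $p$. For $p=2$, the same argument at the real place shows that the field has to be totally real.
\end{rem}

\section{Appendix: Middle convolution of sheaves in general position}

We prove Thm.~\ref{conv}. The formalism is that of Katz \cite{Katz}, Chap.~2. Related results on irreducibility and local monodromy of convolutions are in \cite{De05}.

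\subsection{The middle extension property}

The sheaf $A(x)\otimes A'(t-x)$ on $\AA^1_x\times\AA^1_t$ has trivial monodromy along $x=\infty$. Let $\cG$ be its smooth extension over this line, and let ${\rm pr}:\PP^1\times\AA^1\to\AA^1$ be the projection. By definition, $A*A'=R^1{\rm pr}_*\cG$.

On every fibre we have $H^0=H^2=0$. Otherwise the irreducible sheaves $A^\vee$ and $A'(t-x)$ would be geometrically isomorphic. Then $\Sigma_A=t-\Sigma_{A'}$, so $t$ would be a sum in two different ways. Hence $R{\rm pr}_*\cG[2]=(A*A')[1]$. The Verdier dual of this complex is of the same form, with $A$ and $A'$ replaced by their duals. So both complexes are sheaves placed in degree $-1$. They are therefore perverse and have no punctual quotient. By duality they have no punctual subobject either. Thus $A*A'$ is a middle extension, and it is smooth outside the sums $x+y$.

The same argument applies to $A'=\cL(x)$, for which $A*A'=\MC(A)$.

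\subsection{The Galois modules}

Put $s=1/t$, $\xi=1/x$ and $\xi'=1/(t-x)$. The equation $\xi\xi'=s(\xi+\xi')$ defines a semistable model of $\PP^1_x$ at $s=0$. Its special fibre consists of two lines, with coordinates $x$ and $t-x$. The sheaf $\cG\otimes\cL(t)$ is unramified along them, and its restrictions are $A\otimes A'_\infty$ and $A_\infty\otimes A'$. By Lemma~\ref{degen}, $(A*A')\otimes\cL(t)$ is unramified at $\infty$, and its stalk there is as claimed in (ii). In particular, $A*A'$ has local monodromy $-1$ at $\infty$. The same holds for $\MC(A)$, which therefore lies in $\cT_{-\epsilon}$.

For (iii), assume that $\sqrt{-1}\in K$. The restriction of $\cG$ to $x=\infty$ is then the geometrically constant sheaf $A_\infty\otimes A'_\infty$. Put $C_!=R^1{\rm sum}_!(A\boxtimes A')$. The other direct images with compact supports vanish, and we have an exact sequence
\begin{equation}\label{shriek}
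0\to A_\infty\otimes A'_\infty\to C_!\to A*A'\to0.
\end{equation}
Taking cohomology with compact supports and using the K\"unneth formula, we obtain
$$0\to H(A)\otimes H(A')\to H(A*A')\to (A_\infty\otimes A'_\infty)(-1)\to0.$$
Compose the first map with the restriction
$$H(A*A')=H^2(\PP^1\times\AA^1,\cG)\to H^2(\AA^2,A\boxtimes A').$$
The result is the natural map $H^2_c\to H^2$ for $A\boxtimes A'$, which is an isomorphism. So the sequence splits, and (iii) follows.

\subsection{Restriction to discs}

We now work over $\CC$, with coefficients in $\overline\FF_\ell$. For a disc $\Delta$, consider the Grothendieck group of sheaves on $\Delta$ with finitely many singular points, modulo the class of the constant sheaf. It is free on the non-constant simple perverse sheaves. We write $\equiv$ for equality in this group.

Let $A_\lambda$ be the direct image of $A$ under $x\mapsto\lambda x$. For all but finitely many $\lambda\in\CC^\times$, the points $\lambda x+y$ are pairwise distinct. These values of $\lambda$ form a connected set. So the corresponding sheaves $A_\lambda*A'$ are carried into each other by homeomorphisms of $\CC$ which respect the labelling of the points by $\Sigma_A\times\Sigma_{A'}$.

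Fix $y\in\Sigma_{A'}$ and two small concentric discs $\Delta'\Subset\Delta$ around $y$. Let $\lambda$ be so small that $y+\lambda\Sigma_A\subset\Delta'$ and $\Delta'-\lambda\Sigma_A\Subset\Delta$. For $t\in\Delta'$, the cohomology of $A'(x)\otimes A_\lambda(t-x)$ on $\PP^1\setminus\Delta$ does not depend on $t$. So the class of $A_\lambda*A'$ on $\Delta'$ is minus the class of
$$t\mapsto R\Gamma_c\big(\Delta,A'(x)\otimes A_\lambda(t-x)\big).$$
This expression is additive in $A'|_\Delta$, and it is constant in $t$ if $A'|_\Delta$ is replaced by a constant sheaf. If $\epsilon'=1$, then $A'|_\Delta\equiv-\Lambda_y$. If $\epsilon'=-1$, then $A'|_\Delta\equiv\cL(x-y)$. Hence on $\Delta'$ we have
\begin{equation}\label{cluster}
A_\lambda*A'\equiv
\begin{cases}A_\lambda(t-y)&\text{if }\epsilon'=1,\\ \MC(A_\lambda)(t-y)&\text{if }\epsilon'=-1.\end{cases}
\end{equation}

It follows that the vanishing cycles of $A*A'$ at each point $x+y$ are one-dimensional, with monodromy $\epsilon\epsilon'$. As $A*A'$ is a middle extension, its local monodromy there is a pseudo-reflection of determinant $\epsilon\epsilon'$.

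It also follows that each point of $\Sigma_A\times\Sigma_{A'}$ is singular for exactly one composition factor of the perverse sheaf $(A*A')[1]$. The right hand side of \eqref{cluster} is simple, so all points of $\Sigma_A\times\{y\}$ belong to the same factor. By symmetry, taking $\lambda$ large, the same holds for $\{x\}\times\Sigma_{A'}$. So all points belong to one factor, and any other factor is constant. There is no constant factor, since the local monodromy at $\infty$ is $-1$. This proves (i).

Finally, let $\epsilon'=-1$, and suppose that $A$ contains $U$ by means of $h:\Delta\to\CC$. By \eqref{cluster}, $A*A'$ contains $\MC(A)$. As above, the class of $\MC(A)$ on $\Delta$ is minus the class of
$$t\mapsto R\Gamma_c\big(\Delta,A\otimes\cL(t-x)\big).$$
This expression is additive in $A|_\Delta$, it vanishes on constant sheaves, and it is compatible with the homeomorphism $h$. From $A|_\Delta\equiv h^*U$ we thus get $\MC(A)|_\Delta\equiv h^*\MC(U)$. So $\MC(A)$ contains $\MC(U)$, and (iv) follows by transitivity. \Endproof

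\end{document}
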